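\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\g}{\mathfrak g}
\newcommand{\f}{\mathbf f}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\HB}{\mathcal H^{\mathrm{BM}}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Uh}{\mathbf U^{L/2}}
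\newcommand{\UL}{\mathbf U^{L}}
\newcommand{\tens}{\operatorname{tens}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[An integral homological model for Verma and Weyl modules]{An integral homological model for Verma and Weyl modules of quantum Kac--Moody algebras and their braid representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Martel identified tensor products of integral Verma modules of $U_q\mathfrak{sl}(2)$ with twisted Borel--Moore homology of configuration spaces. We extend his theorem to all symmetrizable Kac--Moody algebras and to Weyl modules. The model is an intersection homology with coefficients in a ring of Laurent polynomials. It is concentrated in the middle degree, it equals the tensor product of the divided power lattices, and mapping classes act on it by the $R$-matrix. We deduce an integral Kohno theorem and a topological characterization of Lusztig's canonical bases of tensor products. We also show that in rank at least two no mixture of ordinary and Borel--Moore homology can play this role.
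\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The following datum is fixed throughout.

\begin{defn}
A \emph{Cartan datum} is a finite set $I$ with a symmetric bilinear form on $\Z^I$ such that $i\cdot i\in\{2,4,\dots\}$ and $a_{ij}=2(i\cdot j)/(i\cdot i)\in\{0,-1,\dots\}$ for $i\ne j$.
\end{defn}

It leads to representations of the braid group $\mathcal B_n$ in two ways. It defines a symmetrizable Kac--Moody algebra $\g$ and a quantum group, whose $R$-matrix acts on tensor products. It also defines a local system on spaces of $I$-coloured points in a disk with $n$ punctures, and mapping classes act on the twisted homology. We identify the two constructions over a ring of Laurent polynomials.

\subsection{Homological representations}

The homological construction starts with Lawrence \cite{Law}. Its relation to quantum groups was found by Felder and Wieczerkowski \cite{FW} and by Schechtman and Varchenko \cite{SV,Var}, and was developed in \cite{JK,Koh}. For $\mathfrak{sl}(2)$, Martel \cite{Mar} obtained an isomorphism with no genericity assumption and no denominators. De Renzi and Martel \cite{DRM} carried the $\mathfrak{sl}(2)$ theory to higher genus, a direction we do not follow.

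Bigelow and Martel \cite{BMa} treated semisimple $\g$. There the Borel--Moore homology is too large: it has a basis of words, and half of the Serre relations fail on it. The Verma module appears as the image of a map between two homologies, as a module over $\Q(q)$.

\subsection{Quantum representations}

Lusztig's divided powers \cite{Lus} define lattices in Verma modules and in integrable modules. The latter lattices are the Weyl modules. They are the objects one specializes to roots of unity and to positive characteristic, and they carry the canonical bases.

Over a field of characteristic zero, intersection complexes on configuration spaces give the small quantum group and its simple modules \cite{BFS}, and more generally Nichols algebras \cite{KS}. They do not give divided powers. For finite type, Gaitsgory \cite{Gai} attached a perverse sheaf to Lusztig's positive part by deforming $q$ over a power series ring. The results closest to ours are the following.

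\begin{theorem}\label{known}
\begin{itemize}
\item[(i)] For $\mathfrak{sl}(2)$, twisted Borel--Moore homology is a tensor product of integral Verma modules, equivariantly for a half integral quantum group and for $\mathcal B_n$ \cite{Mar}.
\item[(ii)] For semisimple $\g$, the image of ordinary homology in Borel--Moore homology gives a module over the $\Q(q)$-algebra $U_q\g$. For one puncture it is the Verma module \cite{BMa}.
\item[(iii)] Over a field of characteristic zero, vanishing cycles of intersection complexes give tensor products of simple modules of the small quantum group \cite{BFS}.
\end{itemize}
\end{theorem}

\subsection{Results of the paper}

We take intersection homology over the Laurent ring itself. We put no condition on collisions of points of one colour, and we put the middle perversity condition on all other collisions. The first choice produces the divided powers and the second produces the Serre relations. Each puncture is either \emph{erased} from the disk or \emph{marked}. Let $\cH$ be the sum of the middle degree groups (Definition \ref{defH}).

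\begin{theorem}[Theorem \ref{structure}, Section \ref{secstructure}]
The intersection homology vanishes outside the middle degree. The module $\cH$ embeds in Borel--Moore homology, and is spanned there by diagrams of disjoint arcs each carrying a single colour.
\end{theorem}

\begin{theorem}[Theorems \ref{model} and \ref{braid}, Section \ref{secmodel}]
For every Cartan datum there is an isomorphism of free modules over the Laurent ring
\[
N_1\otimes\cdots\otimes N_n\longrightarrow\cH .
\]
Here $N_a$ is the integral Verma module at a marked puncture of generic weight, the Weyl module at a marked puncture of dominant weight, and the integral coVerma module at an erased puncture. The isomorphism takes the half integral quantum group to homological operators, and the $R$-matrix to the action of mapping classes. If all weights are dominant, the whole of Lusztig's integral form acts.
\end{theorem}

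With one colour and all punctures erased, this is Theorem \ref{known}(i). In general it replaces the image in (ii) by a homology group and $\Q(q)$ by the Laurent ring, and it removes the finite type hypothesis. It can be specialized to any root of unity and any characteristic (Corollary \ref{special}). Highest weight vectors correspond to absolute intersection homology (Corollary \ref{kohno}).

Having the exact lattice also lets us recover canonical bases.

\begin{theorem}[Theorem \ref{canonical}, Section \ref{seccanonical}]
Suppose all weights are dominant. Up to sign, the canonical basis of the tensor product consists of the classes in $\cH$ that are fixed by a reflection of the disk and whose self-intersection lies in $1+q^{-1}\Z[q^{-1}]$.
\end{theorem}

One might prefer a statement with no intersection homology, as in \cite{Mar}. Proposition \ref{nogo} rules this out in rank at least two, for every theory that allows cycles to reach some collisions and not others. One limitation remains: the divided powers of the $E_i$ are obtained by division, and we have no separate homological construction of them.

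\subsection{Plan of the paper}

Section \ref{secconf} defines the spaces and the homology. Section \ref{secstructure} determines its structure, and Section \ref{secrules} gives rules for computing with diagrams. Section \ref{secalgebra} contains the algebra. The model is established in Section \ref{secmodel}, and Section \ref{seclinks} draws the consequences. Two lemmas on sheaves are proved in the Appendix.

\section{Configuration spaces and homology}\label{secconf}

Put $\cA=\Z[q^{\pm1}]$ and $q_i=q^{i\cdot i/2}$. Let $\cR$ be a ring of Laurent polynomials over $\cA$ in finitely many variables, possibly none, and let $\K$ be its fraction field.

\begin{defn}
A \emph{weight} is a family $s=(s_i)_{i\in I}$ of units of $\cR$. It is \emph{generic} if the $s_i$ are algebraically independent over $\Q(q)$. It is \emph{dominant} if $s_i=q_i^{\lambda_i}$ with $\lambda_i\in\N$. We write $s^\nu=\prod s_i^{\nu_i}$.

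The \emph{punctures} are the points $w_a=a\in\C$, for $1\le a\le n$. Each has a weight $s_a=(s_{a,i})_i$ and is \emph{marked} or \emph{erased}. A marked puncture has a generic or dominant weight, and an erased one has a generic weight. Let $\Sigma$ be $\C$ minus the erased punctures, and let $D=\{z\in\Sigma:\Im z\le1\}$.
\end{defn}

Thus $D$ is a punctured closed disk with one boundary point removed.

\begin{defn}
For $\nu\in\N^I$ and $m=\sum\nu_i$, let $X=X_\nu=\prod_i\operatorname{Sym}^{\nu_i}\Sigma$. Its elements are divisors $\sum\mu_xx$ with $\mu_x\in\N^I$ and $\sum\mu_x=\nu$. A nonzero term is a \emph{cluster}, called \emph{free} if $x$ is not a puncture.

Two divisors lie in the same \emph{stratum} if they have the same multiplicity at each marked puncture and the same multiset of multiplicities of free clusters. A stratum with $d$ free clusters has complex dimension $d$. We use the open sets
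\[
C\overset{j}{\hookrightarrow}U\overset{u}{\hookrightarrow}X .
\]
Here $C$ consists of configurations of $m$ distinct coloured points away from the punctures. The set $U$ consists of divisors away from the punctures in which every cluster has a single colour. For $Z\subset\Sigma$, let $X(Z)$ and $C(Z)$ be the subsets of divisors supported in $Z$.
\end{defn}

As in \cite{BMa}, we describe the local system by angles, which avoids base points.

\begin{defn}[Local system]
A \emph{pair} of $z\in C$ consists of two points of $z$, or of one point of $z$ and a puncture. Put $\omega=q^{i\cdot i'}$ for a pair of points of colours $i,i'$, and $\omega=s_{a,i}^{-1}$ for a point of colour $i$ paired with $w_a$. A \emph{phase} is a real function $\varphi$ on pairs with $x-y\in\R\,e^{\pi\sqrt{-1}\varphi(x,y)}$.

The stalk $L_z$ is the free $\cR$-module of rank one generated by symbols $[\varphi,o]$, where $\varphi$ is a phase and $o$ is an ordering of the points of $z$. The relations are:
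\begin{itemize}
\item adding $1$ to $\varphi$ on one pair multiplies the symbol by the $\omega$ of that pair;
\item permuting $o$ multiplies the symbol by the sign of the permutation.
\end{itemize}
Continuous variation of $(\varphi,o)$ makes $L$ a local system on $C$.
\end{defn}

Let $\cD$ be the category of bounded complexes of sheaves of $\cR$-modules on $X$ whose cohomology is locally constant on strata. For $\cF\in\cD$ and a locally closed subset $\iota:Y\hookrightarrow X$, put
\[
H^k[Y;\cF]=H^k(Y;\iota^!\cF),\qquad\text{and}\qquad H^k(Z;\cF)=H^k[X(Z);\cF]\quad\text{for }Z\subset\Sigma.
\]
These groups push forward along closed inclusions and restrict to open subsets, with the usual long exact sequence.

The maps $j$ and $uj$ are affine, so $\cG=Rj_*L[m]$ and $\cJ=Ru_*\cG$ are perverse (Section \ref{secappendix}). Poincar\'e duality gives $H^k(Z;\cJ)=H^{\BM}_{m-k}(C(Z);L)$.

\begin{defn}\label{defH}
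The \emph{intersection complex} is
\[
\IC=u_{!*}\cG=\operatorname{im}\bigl({}^pH^0(u_!\cG)\to\cJ\bigr).
\]
The \emph{intersection homology} in degree $m-k$ is $H^k(D;\IC)$. We put
\[
\cH=\bigoplus_\nu H^0(D;\IC),\qquad \HB=\bigoplus_\nu H^0(D;\cJ).
\]
\end{defn}

\begin{rmk}
By Deligne's formula \cite[2.1.11]{BBD}, $\IC$ is obtained from $L[m]$ by direct images, truncated at the middle perversity along the strata outside $U$ and not truncated along those inside. If $|I|=1$ and all punctures are erased, then $U=X$ and $\IC=\cJ$. In that case $\cH$ is the module of \cite{Mar} with $t=-q^{-2}$, up to the orientation of the disk.
\end{rmk}

\section{Structure of the homology}\label{secstructure}

\subsection{Examples of classes}

A \emph{diagram} is a finite set of disjoint oriented arcs in $D$, each labelled by a word in $I$. Each arc is homeomorphic to $\R$ and is a closed subset of $\C\setminus\{w_1,\dots,w_n\}$.

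Place points on each arc with the colours spelled by its word. The resulting configurations form a product of open simplices, which is closed in $C(D)$. Orient it by the parameters of the points, taken in an order $o$, and give it the coefficient $[\varphi,o]$ for a continuous phase $\varphi$. This defines a class in $\HB$. The class does not depend on $o$, and changing $\varphi$ multiplies it by a unit.

A diagram is \emph{monochrome} if every word is a power of one letter and no arc ends at a marked puncture. It is \emph{simple} if moreover every word is one letter.

\smallskip
\noindent\textbf{Word diagrams.} Let $\Gamma_a$ be the closed ray going straight down from $w_a$, and let $\Gamma=\Sigma\cap\bigcup\Gamma_a$. A \emph{word diagram} has the arcs $\Gamma_a\setminus\{w_a\}$, oriented downward. It carries the \emph{standard phase}, whose values lie in $(-\frac12,\frac12]$.

\smallskip
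\noindent\textbf{Standard diagrams.} We put coordinates $(x,y)$ on disjoint open sets $\Omega_a\subset\Sigma$.
\begin{itemize}
\item If $w_a$ is marked, $y$ is the distance to $\Gamma_a$ and $\Omega_a=\{y<\frac13\}$. The coordinate $x$ is the signed arc length along a level curve of $y$, measured from its highest point. On $\Gamma_a$ the points $(x,0)$ and $(-x,0)$ coincide.
\item If $w_a$ is erased, $\Omega_a$ is the set of points $a+y\min(1,e^x)-\sqrt{-1}\,e^x$ with $x\in\R$ and $|y|<\frac13$.
\end{itemize}
Let $\Omega=\bigcup\Omega_a$. Then $\Gamma=\{y=0\}$. Let $T=\{x=0\}$, a union of $n$ intervals, and let $p:\Omega\to T$ be the projection $(x,y)\mapsto(0,y)$.

A \emph{standard diagram} is a monochrome diagram whose arcs are level curves of $y$. It has nested loops around the ray of each marked puncture, and parallel arcs from each erased puncture to infinity.

\subsection{Structural result}

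The first lemma is a form of Bigelow's trick \cite[Lemma 3.1]{Big}.

\begin{lemma}\label{collar}
Let $Z\subset\Sigma$ be locally closed and let $Z'$ be closed in $Z$. Suppose that $Z\setminus Z'$ contains no puncture and is homeomorphic to a product $B\times[0,\infty)$. Then $H^*(Z';\cF)\to H^*(Z;\cF)$ is an isomorphism for all $\cF\in\cD$.
\end{lemma}

\begin{proof}
By Lemma \ref{devissage}, it suffices to show that $S\cap(X(Z)\setminus X(Z'))$ has no Borel--Moore homology, for every stratum $S$ and every local system on it. Filter this space by the number $e\ge1$ of clusters in $Z\setminus Z'$. Each piece is a disjoint union of products of a configuration space of $Z'$ and a space of $e$ labelled points in $B\times[0,\infty)$. Translate these $e$ points along $[0,\infty)$ until the lowest one has height $0$. This writes the piece as $Y\times[0,\infty)$, and such a space has no Borel--Moore homology with any local coefficients.
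\end{proof}

The set $D\setminus\Gamma$ is homeomorphic to $\R\times[0,\infty)$, so $H^*(\Gamma;\cF)\cong H^*(D;\cF)$. Since $C(\Gamma)$ is the disjoint union of the cells of the word diagrams, we recover the following fact from \cite{Mar,BMa}.

\begin{coro}\label{words}
The word diagrams form a basis of $\HB$, and $H^k(D;\cJ)=0$ for $k\ne0$.
\end{coro}

There is a second description, transverse to the first.

\begin{prop}\label{transverse}
There is an isomorphism $H^*(D;\cF)\cong H^*_c(X(T);\cF)$, natural in $\cF\in\cD$. For compact $Q\subset X(T)$, it identifies the map $H^*_Q(X(T);\cF)\to H_c^*(X(T);\cF)$ with the push-forward from $H^*[p^{-1}Q;\cF]$.
\end{prop}

\begin{proof}
The homotopy $h_t(x,y)=(tx,y)$ acts on $X(\Omega)$. It fixes $X(T)$, preserves the fibres of $p$, and has $h_0=p$. For $t>0$ it comes from a homeomorphism of $\Omega$ fixing the marked punctures, so it preserves strata. Apply Lemma \ref{contraction} to $X(\Omega)$ and to $X(\Omega)\setminus p^{-1}Q$. This gives $H^*[p^{-1}Q;\cF]\cong H_Q^*(X(T);\cF)$, compatibly with enlarging $Q$.

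For $0<r<\frac13$ let $Z_r=\{|y|\le r\}$, a closed subset of $D$. The compact sets $X(T\cap Z_r)$ are cofinal in $X(T)$, and their preimages are the sets $X(Z_r)$. By Lemma \ref{collar}, $H^*(\Gamma;\cF)$ maps isomorphically to both $H^*(Z_r;\cF)$ and $H^*(D;\cF)$. So $H^*(Z_r;\cF)\cong H^*(D;\cF)$, and we pass to the limit in $r$.
\end{proof}

The next statement is familiar over a field \cite{BFS,KS}.

\begin{coro}\label{exact}
We have $H^k(D;\cF)=0$ if $\cF\in{}^p\cD^{\le0}$ and $k>0$, and also if $\cF\in{}^p\cD^{\ge0}$ and $k<0$. In particular $H^0(D;-)$ is exact on perverse sheaves.
\end{coro}

\begin{proof}
A stratum of complex dimension $d$ meets $X(T)$ and $X(\Gamma)$ in real dimension at most $d$. If $\cF\in{}^p\cD^{\le0}$, its restriction to that stratum lies in degrees $\le-d$. Hence $H^k_c(X(T);\cF)=0$ for $k>0$. The second claim is Lemma \ref{devissage} with $Y=X(\Gamma)$.
\end{proof}

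\begin{thm}\label{structure}
We have $H^k(D;\IC)=0$ for $k\neq0$, and the map $\cH\to\HB$ is injective. Its image is the span of the monochrome diagrams, and the standard diagrams already span it.
\end{thm}

\begin{proof}
The complex $u_!\cG$ lies in ${}^p\cD^{\le0}$. By Corollary \ref{exact}, the vanishing holds and we have maps
\[
H^0(D;u_!\cG)=H^0(D;{}^pH^0u_!\cG)\twoheadrightarrow H^0(D;\IC)\hookrightarrow H^0(D;\cJ).
\]
It remains to find the image of the composite.

Consider a monochrome diagram. The closure $Y$ of its cell in $X$ lies in $U$, because its arcs are disjoint, closed in $\Sigma$ and of one colour each. On $U$ the complexes $u_!\cG$ and $\cJ$ agree. So the class of the diagram comes from $H^0[Y;u_!\cG]$, and lies in the image.

Conversely, Proposition \ref{transverse} gives $H^0(D;u_!\cG)=H^0_c(X(T)\cap U;\cG)$. In $X(T)\cap U$, points of different colours cannot pass each other. So a connected component $Y$ is determined by the sequences of colours read along the $n$ intervals of $T$. Cut these sequences into maximal runs of one colour, say $k_l$ points of colour $i_l$. Choose disjoint open intervals $T_l\subset T$ placed in the same order as the runs, and put
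\[
O=\prod_l X_{k_li_l}(T_l),
\]
an open subset of $Y$.

Decompose $Y$ into cells according to which consecutive points coincide. Each cell is a product of open simplices and lies in one stratum. It meets $O$ in a nonempty open convex subset. So extension by zero is an isomorphism on $H_c^*(-;\cG)$ for each cell. The five lemma, applied along the filtration by dimension, gives $H_c^*(O;\cG)\cong H_c^*(Y;\cG)$.

Every class on $Y$ is therefore supported in a set $Q=\prod X_{k_li_l}(T'_l)$, with $T_l'\subset T_l$ a compact interval. By Proposition \ref{transverse} it comes from $H^0[p^{-1}Q;u_!\cG]$. Since $p^{-1}Q\subset U$, this group is the Borel--Moore homology of the space of configurations with $k_l$ points of colour $i_l$ in the strip $p^{-1}T'_l$, for each $l$. By Lemma \ref{collar} we may shrink each strip to a level curve. So the group is generated by one standard diagram.
\end{proof}

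From now on we regard $\cH$ as a submodule of $\HB$.

\section{Computation rules}\label{secrules}

The rules of this section are versions of those in \cite{Mar,BMa}.

\subsection{Products}

Let $Z,Z'$ be disjoint closed subsets of $\{\Im z\le1\}$ that together contain the punctures. Choose a continuous phase on $Z\times Z'$. Then $L$ splits as an exterior product on $C(Z)\times C(Z')$. So Borel--Moore classes $x$ on $Z$ and $y$ on $Z'$ have a product $x\times y\in\HB$. Reordering the factors creates no sign, since the orientation and the symbol $[\varphi,o]$ change by the same sign.

A closed set $Z$ is \emph{descending} if it contains the punctures and the downward ray from each of its points. For $z\notin Z$ and $y\in Z$, the \emph{upper phase} $\varphi(z,y)=\frac1\pi\arg(z-y)\in(-\frac12,\frac32)$ is then continuous.

\subsection{Diagram rules}

\begin{lemma}[Cutting]\label{cutting}
Let $x$ be a class on a descending set $Z$. Let $Y\subset D\setminus Z$ be a closed region whose oriented boundary consists of arcs $\gamma_1,\dots,\gamma_r$. Give each arc one point of colour $i$, and use the upper phase. Then $\sum_l\gamma_l\times x=0$.
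\end{lemma}

\begin{proof}
The sum is the boundary of the Borel--Moore chain $Y\times x$.
\end{proof}

Put $[k]_i=(q_i^k-q_i^{-k})/(q_i-q_i^{-1})$ and $[k]_i!=[1]_i\cdots[k]_i$.

\begin{lemma}[Fusion]\label{fusion}
In a diagram, replace an arc labelled $i^k$ by $k$ parallel copies labelled $i$. This multiplies the class by a unit times $[k]_i!$. The factor is exactly $q_i^{k(k-1)/2}[k]_i!$ for a horizontal line, if the phase is $0$ along the line and lies in $(0,1)$ between the copies.
\end{lemma}

\begin{proof}
We work in a closed strip around the arc that avoids the other arcs. On configurations of $k$ points in the strip, $L$ is determined up to isomorphism by the monodromy of a half twist. So it suffices to treat a horizontal strip.

By Lemma \ref{collar}, the homology is free of rank one, generated by the line labelled $i^k$. Restrict to configurations with one point in each of $k$ disjoint open vertical slabs. The line restricts to a generator. The parallel copies restrict to $k!$ terms, one for each assignment of copies to slabs. In each term, a pair whose higher point is on the left has phase one more than the standard phase, and contributes $q_i^2$. The other pairs have the standard phase. The total is $\sum_{\sigma\in\mathfrak S_k}q_i^{2\,\mathrm{inv}(\sigma)}=q_i^{k(k-1)/2}[k]_i!$.
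\end{proof}

\section{Quantum algebra}\label{secalgebra}

\subsection{Integral versions}

Let $\f$ be Lusztig's $\N^I$-graded $\Q(q)$-algebra, with generators $\theta_i$ \cite[1.2]{Lus}. Let $\f_\cA$ be the $\cA$-subalgebra generated by the elements $\theta_i^{(k)}=\theta_i^k/[k]_i!$. It is a free $\cA$-module \cite[14.4]{Lus}.

The algebra $\mathbf U$ has generators $E_i$, $F_i$ and commuting invertible elements $K_i$. The $E_i$ satisfy the relations of $\f$, and so do the $F_i$. The other relations are
\[
K_iE_j=q^{i\cdot j}E_jK_i,\qquad K_iF_j=q^{-i\cdot j}F_jK_i,\qquad [E_i,F_j]=\delta_{ij}(K_i-K_i^{-1}).
\]
So our $E_i$ is $q_i-q_i^{-1}$ times Lusztig's, and our $K_i$ is his $\tilde K_i$. The coproduct is
\[
\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i,\qquad\Delta K_i=K_i\otimes K_i.
\]

\begin{defn}
The \emph{half integral version} $\Uh$ is the $\cA$-subalgebra generated by the $E_i$, the $K_i^{\pm1}$ and the $F_i^{(k)}=F_i^k/[k]_i!$. \emph{Lusztig's version} $\UL$ is obtained by adding the elements $E_i^k/\bigl((q_i-q_i^{-1})^k[k]_i!\bigr)$.
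\end{defn}

Both are stable under $\Delta$. For $\mathfrak{sl}(2)$, $\Uh$ is the algebra of \cite{JK,Mar}, with the factor $q-q^{-1}$ moved from $F$ to $E$.

\subsection{Verma, Weyl and coVerma modules}

An \emph{$s$-module} is an $\N^I$-graded module over $\cR$ or $\K$ whose degree $0$ part is free on one vector $v$. It carries operators $E_i$ and $F_i$ of degrees $-i$ and $i$, such that $[E_i,F_j]=\delta_{ij}(K_i-K_i^{-1})$. Here $K_i$ acts in degree $\nu$ by $s_iq^{-i\cdot\nu}$. A vector is \emph{singular} if all the $E_i$ kill it.

\begin{defn}
For generic $s$, let $M(s)=\K\otimes\f\,v$ be the Verma module of highest weight $s$. For dominant $s$, let $M(s)$ be its integrable quotient. In both cases let $V(s)\subset M(s)$ be the $\cR$-span of the vectors $F_{i_1}^{(k_1)}\cdots F_{i_r}^{(k_r)}v$. This is the \emph{integral Verma module}, respectively the \emph{Weyl module}.
\end{defn}

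The module $V(s)$ is stable under $\Uh$. For generic $s$ it is free because $\f_\cA$ is. For dominant $s$ it is free and stable under $\UL$ \cite[19.3]{Lus}, and $M(s)$ has no nonzero singular vector outside degree $0$ \cite[6.2.3]{Lus}.

\begin{defn}
For generic $s$, the \emph{integral coVerma module} $V^\vee(s)$ is $\cR\otimes\f_\cA$, with $v=1$ and the operators
\[
E_i\theta_j=\delta_{ij},\qquad E_i(xy)=(E_ix)y+q^{-i\cdot|x|}x(E_iy),\qquad
F_ix=s_i\,x\theta_i-s_i^{-1}q^{i\cdot|x|}\theta_ix .
\]
Here $|x|$ is the degree of $x$.
\end{defn}

These $E_i$ are the conjugates of Lusztig's derivations ${}_ir$ by the bar involution. They preserve $\f_\cA$ and have no common kernel outside degree $0$ \cite[1.2.12--1.2.15]{Lus}. Substituting the formulas shows that $V^\vee(s)$ is an $s$-module. The two terms of $F_i$ commute up to $q_i^2$, so the quantum binomial formula shows that $F_i^{(k)}$ preserves $V^\vee(s)$. For $\mathfrak{sl}(2)$, the basis $q^{k(k-1)/2}\theta^{(k)}$ identifies $V^\vee(s)$ with the module called the Verma module in \cite{JK,Mar}.

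The next lemma is a form of the classical embedding of $\f$ in the quantum shuffle algebra. Let $W(s)$ be the free $\cR$-module on words in $I$. Let $E_i$ erase the last letter of a word if that letter is $i$, and kill the word otherwise.

\begin{lemma}\label{shuffle}
\begin{itemize}
\item[(a)] There are unique operators $F_j$ making $W(s)$ an $s$-module.
\item[(b)] For every $s$-module $N$ there is a unique graded map $\varepsilon:N\to W(s)$ that sends $v$ to the empty word and commutes with the $E_i$. It also commutes with the $F_j$. (If $N$ is defined over $\K$, extend the scalars of $W(s)$.)
\item[(c)] The map $\varepsilon$ is injective on $M(s)$ and on $V^\vee(s)$. For generic $s$ it identifies $M(s)$ with $\K\otimes V^\vee(s)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\nu\ne0$ the map $(E_i)_i:W(s)_\nu\to\bigoplus_iW(s)_{\nu-i}$ is bijective. So the commutation relation defines $F_j$ by induction on the degree, and the condition $E_i\varepsilon=\varepsilon E_i$ defines $\varepsilon$ in the same way. The operator $\varepsilon F_j-F_j\varepsilon$ commutes with the $E_i$, so it vanishes by induction. This proves (a) and (b).

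A homogeneous element of least degree in $\ker\varepsilon$ is singular. This gives injectivity for $V^\vee(s)$, and for $M(s)$ when $s$ is dominant.

Let $s$ be generic. In $V^\vee(s)$, the vector $s^{-\nu}F_{i_r}\cdots F_{i_1}1$ is a polynomial in the variables $s_i^{-2}$, with constant term $\theta_{i_1}\cdots\theta_{i_r}$. As the $s_i$ are algebraically independent, these vectors span $\K\otimes\f_\nu$. Hence $\varepsilon(M(s))=\varepsilon(\K\otimes V^\vee(s))$. The two modules have the same finite dimension in each degree, which proves (c).
\end{proof}

In particular $V^\vee(s)$ is a $\Uh$-module. We put
\[
N_a=V(s_a)\ \text{ if $w_a$ is marked},\qquad N_a=V^\vee(s_a)\ \text{ if $w_a$ is erased}.
\]
We regard $N_a$ as a submodule of $W(s_a)$. In both cases $\K\otimes N_a=M(s_a)$. Since all these modules are free, $\bigotimes N_a$ embeds in $\bigotimes W(s_a)$.

\subsection{Braiding}

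Let $\Theta=1\otimes1+\sum_{\nu\ne0}\Theta_\nu$ be the quasi-$R$-matrix. The term $\Theta_\nu$ has degree $\nu$ in the $F_i$ on the first factor and in the $E_i$ on the second. For $x\in M(s)_\mu$ and $y\in M(s')_\nu$, put
\[
\check R(y\otimes x)=s^\nu s'^\mu q^{-\mu\cdot\nu}\,\Theta(x\otimes y).
\]
This is Lusztig's $R$-matrix \cite[32.1]{Lus}, normalized to send $v\otimes v$ to $v\otimes v$.

The map $\check R:M(s')\otimes M(s)\to M(s)\otimes M(s')$ is $\mathbf U$-linear, also for generic weights. Indeed, the scalar factor carries the opposite coproduct to the conjugate coproduct $\bar\Delta$, and $\Delta(b)\Theta=\Theta\bar\Delta(b)$ for all $b\in\mathbf U$ \cite[4.1.2]{Lus}. We have
\begin{equation}\label{Rtop}
\check R(v\otimes x)=s'^\mu\,x\otimes v .
\end{equation}

\begin{rmk}\label{generate}
Under the $F_i$, the module $M(s')\otimes M(s)$ is generated by $v\otimes M(s)$. This follows from the formula for $\Delta F_i$, by induction on the degree of the first factor. In the same way, $N\otimes M(s)$ is generated by $N\otimes v$ for any tensor product $N$ of such modules.
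\end{rmk}

\section{Homological model}\label{secmodel}

\subsection{Homological action of the quantum group}

The operators below follow \cite{FW,Mar,BMa}. We define them on $\HB$. Let $K_i$ act in degree $\nu$ by $q^{-i\cdot\nu}\prod_as_{a,i}$.

\begin{defn}[The operators $F_i^{(k)}$]
Let $\ell=\{\Im z=1\}$, oriented from left to right. By Lemma \ref{collar}, a class $x\in\HB$ comes from a unique class on $\{\Im z\le c\}$, for any $0<c<1$. Put
\[
F_i^{(k)}x=q_i^{k(k-1)/2}\,(\ell\text{ labelled }i^k)\times x .
\]
We use the phase $0$ along $\ell$, and the upper phase between $\ell$ and the rest. We write $F_i=F_i^{(1)}$.
\end{defn}

By Lemma \ref{cutting}, the line $\ell$ in $F_ix$ can be replaced by any arc that passes from left to right around a descending set supporting $x$. Lemma \ref{fusion} then gives
\begin{equation}\label{divided}
F_i^k=[k]_i!\,F_i^{(k)}.
\end{equation}

\begin{defn}[The operators $E_i$]
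For large $\rho$, let $D^{\rm in}$ be the part of $D$ where $|\Re z|<\rho$ and $\Im z>-\rho$. Let $D^{\rm out}$ be the complement of its closure in $D$. By Lemma \ref{collar}, restriction identifies $\HB$ with the homology of $C(D^{\rm in})$. Also $H_1^{\BM}(D^{\rm out})=\cR$, generated by any ray oriented toward infinity.

The \emph{outer phase} between $D^{\rm out}$ and $D^{\rm in}$ is the continuous phase that equals $\frac12$ when the outer point lies directly below the inner one. Restrict a class to the configurations that have one point of colour $i$ in $D^{\rm out}$ and all other points in $D^{\rm in}$. The K\"unneth isomorphism for the outer phase turns the result into a class of degree $\nu-i$. This defines $E_i$.
\end{defn}

On a diagram, $E_i$ is a sum over the ends at infinity whose nearest letter is $i$. Each term is the diagram with that letter erased. Its sign is $+$ if the arc is oriented toward that end, and $-$ otherwise. It is multiplied by the factor that converts the phase of the erased point into the outer phase.

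By Corollary \ref{words}, sending $n$ words to their word diagram defines an isomorphism
\[
\tens:W(s_1)\otimes\cdots\otimes W(s_n)\longrightarrow\HB .
\]
Let $D_a=\{|\Re z-a|\le\frac13,\ \Im z\le\frac13\}$. By Lemma \ref{collar}, the homology of $C(D_a)$, formed with the single puncture $w_a$, also has a basis of words. So $\tens$ is the product of classes on the sets $D_a$, taken with the standard phase.

\begin{prop}\label{operators}
The map $\tens$ commutes with $E_i$, $F_i$ and $K_i$, where these act on the left side through the coproduct.
\end{prop}

\begin{proof}
The claim for $K_i$ is clear.

\emph{The operator $E_i$.} Consider a point of colour $i$ far down on $\Gamma_a$. Its standard phase with a point of $\Gamma_b$, or with $w_b$, equals the outer phase if $b\ge a$. It equals the outer phase minus $1$ if $b<a$. For such $b$, the product of the resulting factors $\omega^{-1}$ is the eigenvalue of $K_i$ on the $b$th word. Hence $E_i$ acts as
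\[
\sum_aK_i\otimes\cdots\otimes K_i\otimes E_i\otimes1\otimes\cdots\otimes1 .
\]

\emph{The commutator.} Let $x$ be a word diagram. Then $F_jx$ is the diagram $x$ together with $\ell$, and we apply $E_i$ to it. Between the end of a ray and $\ell$, the upper and outer phases both lie in $(0,1)$, so they agree. The ends of the rays therefore contribute $F_jE_ix$.

If $i=j$, the two ends of $\ell$ also contribute. At the right end the upper phase is the outer phase minus $1$, which gives $K_ix$. At the left end it is the outer phase plus $1$, and the sign is negative, which gives $-K_i^{-1}x$. So $[E_i,F_j]=\delta_{ij}(K_i-K_i^{-1})$. For $n=1$, Lemma \ref{shuffle}(a) now shows that the homological $F_i$ is the operator $F_i$ of $W(s_1)$.

\emph{The operator $F_i$.} Let $\gamma_a=\partial D_a$, oriented up its left side and down its right side. Lemma \ref{cutting} gives $F_ix=\sum_a\gamma_a\times x$. Between $\gamma_a$ and $\Gamma_b$, the upper phase is the standard phase if $b<a$. It is the standard phase plus $1$ if $b>a$, which gives $K_i^{-1}$ on the $b$th word. On the $a$th word, the product with $\gamma_a$ is the operator $F_i$ for one puncture. Hence $F_i$ acts as
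\[
\sum_a1\otimes\cdots\otimes1\otimes F_i\otimes K_i^{-1}\otimes\cdots\otimes K_i^{-1}.\qedhere
\]
\end{proof}

\subsection{Identification of the lattice}

\begin{thm}\label{model}
The map $\tens$ restricts to an isomorphism
\[
N_1\otimes\cdots\otimes N_n\longrightarrow\cH .
\]
The homological operators $E_i$, $K_i^{\pm1}$ and $F_i^{(k)}$ preserve $\cH$, and the isomorphism is one of $\Uh$-modules. If all weights are dominant, the action on $\cH$ extends uniquely to $\UL$.
\end{thm}

\begin{proof}
By Theorem \ref{structure}, $\cH$ is spanned by standard diagrams. Up to a unit, each of them is the image under $\tens$ of $n$ standard diagrams with one puncture. So it suffices to show, for one puncture $w_a$, that the standard diagrams span $N_a$ inside $W(s_a)$.

Let $w_a$ be marked. The simple standard diagram with colours $i_1,\dots,i_r$, read from the inside out, is $F_{i_r}\cdots F_{i_1}v$ when we use upper phases. The module $W(s_a)$ is torsion free. So by Lemma \ref{fusion}, the standard diagram with labels $i_1^{k_1},\dots,i_r^{k_r}$ is a unit times $F_{i_r}^{(k_r)}\cdots F_{i_1}^{(k_1)}v$. These vectors span $V(s_a)$.

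Let $w_a$ be erased. Write $c(i_1,\dots,i_r)$ for the simple standard diagram with these colours from left to right and its arcs oriented downward. Take its phases with $w_a$ in $(0,1)$. Between two arcs, take the continuous phase that is standard on their vertical parts. The computation of $E_i$ in Proposition \ref{operators} gives
\[
E_i\,c(i_1,\dots,i_r)=\sum_{l:\,i_l=i}q^{-i\cdot(i_1+\dots+i_{l-1})}\,c(i_1,\dots,\widehat{i_l},\dots,i_r).
\]
This is the rule for $E_i(\theta_{i_1}\cdots\theta_{i_r})$. The $E_i$ are jointly injective on $W(s_a)$ outside degree $0$, so by induction $c(i_1,\dots,i_r)=\varepsilon(\theta_{i_1}\cdots\theta_{i_r})$. By Lemma \ref{fusion}, the standard diagrams are then, up to units, the images of the monomials $\theta_{i_1}^{(k_1)}\cdots\theta_{i_r}^{(k_r)}$. These span $V^\vee(s_a)$.

Equivariance follows from Proposition \ref{operators} and \eqref{divided}. A tensor product of Weyl modules is stable under $\UL$, and the extension is unique because $\cH$ is torsion free.
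\end{proof}

\begin{coro}\label{special}
Let $k$ be any commutative $\cR$-algebra. Then $\bigoplus_\nu H^*(D;\IC\otimes^L_\cR k)$ is concentrated in degree $0$, where it equals $k\otimes_\cR(N_1\otimes\cdots\otimes N_n)$.
\end{coro}

\begin{proof}
Combine Proposition \ref{transverse}, the projection formula for $H_c^*$, and the freeness of $\cH$.
\end{proof}

\begin{rmk}
The intersection complex must be formed before specializing. Take $\mathfrak{sl}(2)$, one marked puncture of weight $q^\lambda$ with $\lambda>0$, and $m=1$. Over a field in which $q^{2\lambda}=1$ the local system is trivial, and the intersection complex formed over that field has $H^0(D;-)=0$. The corresponding weight space of the Weyl module has rank one.
\end{rmk}

\subsection{Homological braid action}

Let the punctures move along a path in $\{\Im z<1\}$, keeping their weights and types. Extend the motion to an isotopy with compact support in that open half plane. Following phases continuously along the isotopy identifies the initial and final local systems. The isotopy preserves the strata and $U$. So it induces compatible \emph{transport} isomorphisms on $\cH$ and $\HB$, which depend only on the homotopy class of the path.

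Transport commutes with $E_i$ and $F_i^{(k)}$. Indeed, the support of the isotopy avoids $\ell$ and $D^{\rm out}$, and the upper and outer phases are carried to themselves.

Let $\sigma_a$ be transport along the clockwise half turn that exchanges $w_a$ and $w_{a+1}$. The $\sigma_a$ define an action of the braids that preserve weights and types. This is all of $\mathcal B_n$ when the punctures are alike.

\begin{thm}\label{braid}
Under the isomorphism of Theorem \ref{model}, $\sigma_a$ acts as $\check R$ on the factors $a$ and $a+1$, and as the identity on the others.
\end{thm}

\begin{proof}
The isotopy can be supported in a vertical strip that contains $\Gamma_a$ and $\Gamma_{a+1}$ and avoids the other rays. Standard phases between the strip and those rays are preserved. So $\sigma_a$ acts on the two factors only, and we may assume $n=2$.

Both $\sigma_1$ and $\check R$ commute with the $F_i$. By Remark \ref{generate} it suffices to compare them on $v\otimes x$. We may take for $x$ a word of degree $\mu$.

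During the half turn, $w_1$ passes above $w_2$, so it never meets the downward ray from $w_2$. Carry the word $x$ on this moving ray. Pulled back by the isotopy, this is a proper isotopy of diagrams, so it computes the transport. Phases within the ray stay equal to $\frac12$.

For $z$ on the ray, the number $\frac1\pi\arg(w_1-z)\in(-\frac12,\frac32)$ varies continuously. At the start it is the standard phase plus $1$, and at the end it is the standard phase. So the transported phase of the pair $\{z,w_1\}$ is the standard phase minus $1$. Each point of colour $i$ thus contributes $s_{1,i}$. Hence $\sigma_1(v\otimes x)=s_1^\mu\,x\otimes v$, which agrees with \eqref{Rtop}.
\end{proof}

\section{Links with previous works}\label{seclinks}

\subsection{An integral Kohno theorem for all Cartan data}

Let $D^{\rm abs}$ be the part of $D$ where $0\le\Re z\le n+1$ and $\Im z\ge-1$. The group $H^0(D^{\rm abs};\IC)$ is the absolute version of our homology. For one colour and erased punctures it is Lawrence's representation. The next result extends the theorem of Kohno \cite{Koh} and its integral form in \cite{Mar}.

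\begin{coro}\label{kohno}
Push-forward identifies $\bigoplus_\nu H^0(D^{\rm abs};\IC)$ with the module of singular vectors of $N_1\otimes\cdots\otimes N_n$, compatibly with the braid action.
\end{coro}

\begin{proof}
Put $\Lambda=[w_1,w_n]\cap\Sigma$ and $\Lambda'=\Lambda\cup(\Gamma_1\cap\Sigma)$. By Lemma \ref{collar}, we may replace $D^{\rm abs}$ by $\Lambda$ and $D$ by $\Lambda'$. Let $Y=X(\Lambda')\setminus X(\Lambda)$. Lemma \ref{devissage} gives $H^{-1}[Y;\cF]=0$ for every perverse $\cF$. Hence
\[
H^0(\Lambda;\cF)=\ker\bigl(H^0(\Lambda';\cF)\to H^0[Y;\cF]\bigr).
\]
The same vanishing for $\cJ/\IC$ shows that $H^0[Y;\IC]\to H^0[Y;\cJ]$ is injective. So $H^0(\Lambda;\IC)=\cH\cap H^0(\Lambda;\cJ)$ inside $\HB$.

The diagrams with a word on each edge of $\Lambda'$ form a basis of $\HB$. Up to a unit, $E_i$ erases the last letter on $\Gamma_1$ if it is $i$, and it kills the diagram otherwise. So the singular vectors of $\HB$ are spanned by the basis diagrams with no letter on $\Gamma_1$. These span $H^0(\Lambda;\cJ)$. Finally, braids can be supported in $D^{\rm abs}$, which gives equivariance.
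\end{proof}

\subsection{Canonical bases}\label{seccanonical}

For $\mathfrak{sl}(2)$, Frenkel, Kirillov and Varchenko \cite{FKV} constructed the dual canonical basis of a tensor product by explicit cycles. Bigelow and Martel \cite{BMa} expressed the hope of relating their model to the theory of canonical bases. We give a characterization for all $\g$, though not explicit cycles. The ideas of reading the bar involution as a reflection, and the contravariant form as an intersection form, go back to \cite{FKV} and \cite{SV,Var}.

Let $\cR=\cA$, and let all weights be dominant. We use two known facts.

\begin{itemize}
\item[(B1)] Each $V(s_a)$ has a symmetric bilinear form with $(v,v)=1$ and
\[
(1-q_i^{-2})(F_ix,y)=(x,K_i^{-1}E_iy).
\]
Its canonical basis is orthonormal modulo $q^{-1}\Z[q^{-1}]$ \cite[19.1.2, 19.3.3]{Lus}. We give the tensor product the product form.
\item[(B2)] The tensor product has an involution $\Psi$, antilinear for $q\mapsto q^{-1}$. It commutes with the $F_i$, fixes $v\otimes\dots\otimes v$, and satisfies $\Psi(x\otimes v)=\Psi(x)\otimes v$. The \emph{canonical basis} is an $\cA$-basis fixed by $\Psi$. Its transition matrix to the tensor product of the canonical bases is the identity modulo $q^{-1}\Z[q^{-1}]$ \cite[27.3]{Lus}, \cite{BW}.
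\end{itemize}

\noindent\textbf{The reflection.} Move the punctures to the positions $w'_a=1-(n-a)\sqrt{-1}$, keeping $\Re w_a+\Im w_a$ increasing in $a$. This condition is convex, so the transport is well defined. The reflection in the line $\Re z=1$ now fixes every puncture. It lifts antilinearly to $L$ by $[\varphi,o]\mapsto[1-\varphi,o]$. Let $\psi$ be $(-1)^m$ times the induced involution of $\HB$. It preserves the span of the monochrome diagrams, which is $\cH$.

\smallskip
\noindent\textbf{The intersection form.} Let $x$ be a simple standard diagram. Its complex conjugate $\bar x$, with phase $-\varphi$, has coefficients in the dual local system $L^\vee$. It meets $C(D)$ in a compact cube whose boundary lies in $\partial C(D)$. So it has an intersection number $\langle x,y\rangle\in\cA$ with every $y\in\HB$ of the same degree. We normalize signs by multiplying the $m$ planar crossing signs, where an arc crossing a downward arc from left to right counts $+1$. Classes of different degrees are declared orthogonal.

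\begin{thm}\label{canonical}
On $\cH$ we have $\psi=\Psi$. The intersection numbers extend to a bilinear form, given in degree $\nu$ by
\[
\langle x,y\rangle=\prod_i(1-q_i^{-2})^{\nu_i}\,(x,y).
\]
A class $x\in\cH$ belongs to the canonical basis up to sign if and only if $\psi x=x$ and $\langle x,x\rangle\in1+q^{-1}\Z[q^{-1}]$.
\end{thm}

\begin{proof}
The reflection reverses $\ell$ and preserves the interval of phases $(0,1)$. With the sign $(-1)^m$, this shows that $\psi$ commutes with the $F_i$. It fixes the empty diagram.

Next consider $x\otimes v$, with $n\ge2$. We transport it in two steps. First move $w_1,\dots,w_{n-1}$ to their new positions, by an isotopy supported to the left of $w_n$. By Lemma \ref{collar}, $x$ can then be represented on $\{\Re z\le\frac43,\ \Im z\le-\frac12\}$. There its phases with $w_n$ lie in $(0,\frac12)$. Then slide $w_n$ along the real axis to $1$. The phases stay in $(0,1)$. So in the new position, $x\otimes v$ is the push-forward of $x$ from the half plane $\{\Im z\le-\frac12\}$, with phases to $w_n$ in $(0,1)$. The reflection preserves this description. Hence $\psi(x\otimes v)=\psi(x)\otimes v$. By Remark \ref{generate} and induction on $n$, we get $\psi=\Psi$.

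Now let $x$ be the simple standard diagram representing a tensor product of monomials, the $a$th being $F_{i_r}\cdots F_{i_1}v$. Each conjugate loop around $w_a$ crosses $\Gamma_a$ once, positively, and meets no other ray. Outer loops cross lower down. So $\bar x$ meets the cell of exactly one word diagram, in exactly one point, and the $a$th word of that diagram is $i_1\cdots i_r$.

At this point the two phases agree on pairs taken from different rays. On pairs within $\Gamma_a$, the phase of $\bar x$ is $-\frac12$ and that of the word diagram is $\frac12$. Each such pair contributes its $\omega$. So the $a$th ray contributes
\[
\prod_{l=1}^r s_{a,i_l}^{-1}\,q^{i_l\cdot(i_1+\dots+i_{l-1})}.
\]
This is the scalar by which $K_{i_1}^{-1}E_{i_1}\cdots K_{i_r}^{-1}E_{i_r}$ takes the word $i_1\cdots i_r$ to the empty word. The same operator kills the other words of that degree. By (B1), the formula for $\langle x,y\rangle$ follows for all $y\in\cH$. Such classes $x$ span $\K\otimes\cH$, so the formula defines the bilinear extension.

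By (B1) and (B2), the canonical basis $\{b\}$ is fixed by $\psi$ and is orthonormal for $\langle\,,\rangle$ modulo $q^{-1}\Z[q^{-1}]$. Conversely, let $x=\sum c_bb$ satisfy the two conditions. The $c_b$ are invariant under $q\mapsto q^{-1}$. Let $e\ge0$ be the largest exponent of $q$ occurring in them, and let $c_{b,e}$ be its coefficients. The leading term of $\langle x,x\rangle$ is $(\sum_bc_{b,e}^2)\,q^{2e}$. So $e=0$ and $x=\pm b$ for one $b$.
\end{proof}

\subsection{Borel--Moore homology is not enough}

A \emph{mixed extension} is a complex obtained from $L[m]$ by adding the strata one at a time, using at each step either the derived direct image or the extension by zero. Mixed extensions compute ordinary homology, Borel--Moore homology, and the theories in which cycles may reach some strata and not others.

\begin{prop}\label{nogo}
Let $i\neq j$ and $\nu=(1-a_{ij})i+j$. There is no mixed extension $\cF$ for which $H^*(D;\cF)$ is concentrated in one degree and has the rank of $(N_1\otimes\cdots\otimes N_n)_\nu$.
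\end{prop}

\begin{proof}
We claim that the stalks of $\cF$ outside $C$ have Euler characteristic $0$. This is clear for an extension by zero. For a direct image, the stalk is the cohomology of the compact link of the new stratum. Rotate each free cluster about its centre of mass, and each other cluster about its puncture. This is a circle action on the link that preserves strata and has no fixed point. So every stratum of the link has compactly supported Euler characteristic $0$, and the claim follows.

By Proposition \ref{transverse}, $H^*(D;\cF)$ therefore has the same Euler characteristic as $H^*(D;\cJ)$, namely the rank of $(\bigotimes W(s_a))_\nu$. The Serre relation in degree $\nu$ gives $\dim\f_\nu<\operatorname{rank}W(s_1)_\nu$. So that rank is strictly larger than the rank of $(\bigotimes N_a)_\nu$.
\end{proof}

\section{Appendix}\label{secappendix}

\subsection{Perverse sheaves over a ring}

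The ring $\cR$ is Noetherian of finite global dimension, so the theory of \cite{BBD} and \cite[Chapter 3]{Ach} applies. Near a divisor, $X$ is a product of spaces of divisors in small disjoint disks. Translation splits off the centre of mass of each free cluster. So the stratification is locally a product along each stratum, and $\cD$ is stable under the functors attached to inclusions of unions of strata.

For a stratum $\iota_S:S\hookrightarrow X$, write $d$ for its complex dimension. We have $\cF\in{}^p\cD^{\le0}$ if each $\iota_S^*\cF$ lies in degrees $\le-d$. We have $\cF\in{}^p\cD^{\ge0}$ if each $\iota_S^!\cF$ lies in degrees $\ge-d$. For an open embedding, extension by zero preserves ${}^p\cD^{\le0}$. If the embedding is affine, the derived direct image preserves constructible perverse sheaves.

\begin{lemma}\label{devissage}
Let $Y\subset X$ be locally closed.
\begin{itemize}
\item[(a)] If every $Y\cap S$ has no Borel--Moore homology with any local coefficients, then $H^*[Y;\cF]=0$ for all $\cF\in\cD$.
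\item[(b)] If every $Y\cap S$ is a finite union of cells of real dimension at most $\dim_\C S$, then $H^k[Y;\cF]=0$ for $k<0$ and $\cF\in{}^p\cD^{\ge0}$.
\end{itemize}
\end{lemma}

\begin{proof}
Filter $X$ by closed unions of strata. Then $\cF$ is an iterated extension of the complexes $R\iota_{S*}\iota_S^!\cF$. These are in turn iterated extensions of complexes $R\iota_{S*}M[d-e]$, with $M$ a local system on $S$. If $\cF\in{}^p\cD^{\ge0}$, only $e\ge0$ occurs. Base change and Poincar\'e duality give
\[
H^k[Y;R\iota_{S*}M[d-e]]=H^{\BM}_{d+e-k}(Y\cap S;M).
\]
Both claims follow.
\end{proof}

\subsection{Contractions}

\begin{lemma}\label{contraction}
Let $Y\subset X$ be open. Let $h:Y\times[0,1]\to Y$ be a homotopy such that $h_1$ is the identity and $h_0$ is a retraction onto a subspace $Y_0$ fixed by all $h_t$. Suppose that $h_t(y)$ lies in the stratum of $y$ for $t>0$. Then restriction $H^*(Y;\cF)\to H^*(Y_0;\cF)$ is an isomorphism for all $\cF\in\cD$.
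\end{lemma}

\begin{proof}
On each segment $\{y\}\times[0,1]$, the cohomology sheaves of $h^*\cF$ are constant over $(0,1]$. Since $H_c^*((0,1])=0$, the cohomology of the segment is the stalk at $0$. By proper base change, the restriction
\[
r_0:H^*(Y\times[0,1];h^*\cF)\to H^*(Y;h_0^*\cF)
\]
is an isomorphism. Let $r_1$ be restriction to $t=1$, and put $\lambda=r_1r_0^{-1}h_0^*:H^*(Y_0;\cF)\to H^*(Y;\cF)$. Restriction followed by $\lambda$ is $r_1h^*$, which is the identity. The other composite is the map $\lambda$ attached to the constant homotopy of $Y_0$, so it is also the identity.
\end{proof}

\end{document}
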